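\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\eps{{\varepsilon}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\St{{\mathbb S}}
\def\T{{\mathbb T}}
\def\ov{\overline}
\def\wt{\widetilde}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[lemma]{Notation}

\title[Hyperbolicity for the tricorn and real cubics]{Density of hyperbolicity for the tricorn and for real cubic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

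\begin{abstract}
We study two families which depend only real-analytically on their parameters: the antiholomorphic polynomials $\ov z^d+c$, and the real cubic polynomials with non-real critical points. We prove that the first can contain an open set of non-hyperbolic maps only if the holomorphic family $z^d+c$ does, and the second only if $z^2+c$ does. Together with the recent proof that the Mandelbrot set is locally connected, this gives the density of hyperbolicity in the tricorn family and among all real cubic polynomials. The main step excludes open sets of maps with infinitely many antiholomorphic renormalizations. It rests on uniform bounds in the complexified family, which replace the $\lambda$-lemma.
\end{abstract}

\section{Introduction}

In his study of real cubic polynomials \cite{Mi92}, Milnor observed that when the two critical points are complex conjugate, the parameter plane contains small copies of two sets. One is the Mandelbrot set. The other is the connectedness locus of $\ov z^2+c$, the \emph{tricorn}. For $\ov z^d+c$ the connectedness locus is called a \emph{multicorn}. The first question about any such family is whether the hyperbolic maps, those whose critical orbits all converge to attracting cycles or to infinity, are dense in it.

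In the holomorphic family $z^2+c$, density follows from the local connectivity of the Mandelbrot set (MLC), by Douady and Hubbard \cite{DH84}. A long series of partial results on MLC, among them \cite{L}, \cite{K} and \cite{KKL}, has recently led to a proof in the preprint \cite{MLC}. For real quadratic polynomials, density is due to Graczyk and \'Swi\k{a}tek \cite{GS} and to Lyubich \cite{L}. Kozlovski, Shen and van Strien \cite{KSS} extended it to real polynomials of any degree, as dynamical systems on the real line. Their theorem does not control non-real critical points. So it leaves open the part of the real cubic family in which the tricorn appears, as well as the tricorn itself.

These two families are totally real slices of holomorphic families, and density in a family says nothing about a slice. The Ma\~n\'e--Sad--Sullivan theory \cite{MSS} does not apply to them, so an open set without bifurcations is not known beforehand to consist of quasiconformally conjugate maps. The difference with the holomorphic case is already visible locally. An antiholomorphic parabolic point of codimension $k$ is unfolded by $k$ real parameters, as in Rousseau's classification of these unfoldings \cite{R}. Hence parabolic parameters fill arcs in the multicorns \cite{MNS}. Along these arcs the multicorns fail to be locally connected and path connected \cite{HS}, and the straightening maps of small tricorns are discontinuous \cite{IM}. In particular, the analogue of MLC is false, and the argument of \cite{DH84} cannot be copied.

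In this paper we show that these phenomena create no new open sets of non-hyperbolic maps. If hyperbolicity is dense in $z^d+c$, then it is dense in $\ov z^d+c$. If it is dense in $z^2+c$, then it is dense among real cubic polynomials (Theorem~\ref{thm:main}). Using \cite{MLC}, we conclude that hyperbolicity is dense in the tricorn family and among real cubics (Corollary~\ref{cor:main}). That preprint is used only in this last deduction. For $d\geq3$ our result remains conditional on the holomorphic conjecture.

Finitely renormalizable maps are handled by the rigidity theorem of Kozlovski and van Strien \cite{KS}, and holomorphic renormalizations lead back to $z^d+c$. What remains are the maps with infinitely many antiholomorphic renormalizations. As in \cite{R} and \cite{IM}, we complexify the parameters. We prove a priori bounds which hold uniformly on a complex neighborhood of each small copy, including parameters at which the renormalization is disconnected. From them we construct a proper holomorphic map of bounded degree from this neighborhood onto a bidisk. The Schwarz lemma then bounds the size of the copy in Teichm\"uller space.

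Several ideas are borrowed. The study of a degenerating renormalization through its wide arcs is due to Kahn \cite{K}. Hyperbolic area has recently been used as a counting device by Ye \cite{Y} and Drach \cite{Dr}, and in \cite{Br}. For quadratic polynomials, the passage from bounds to rigidity through the parameter plane goes back to Lyubich \cite{L}, and primitive copies are treated in \cite{MLC}. Further recent rigidity results for complex polynomials are in \cite{LC}. We need the bounds for two interacting critical orbits which may escape, and we prove them from scratch.

\section{Preparation of the families}

\subsection{Generalities and notations}

\begin{notation}
We denote by $\sigma$ the complex conjugation, by $D(z,r)$ a round disk, and by $\rho_\Omega$ the density of the hyperbolic metric of a domain $\Omega$. The Teichm\"uller distance is the logarithm of the least dilatation.
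\end{notation}

We consider two families with two real parameters:
\begin{enumerate}
\item the maps $f=\ov z^d+c$, $c\neq0$, and their second iterates $P=(z^d+\ov c)^d+c$;
\item the real cubics $P=\pm z^3+Az+B$ with $\pm A>0$, for which we set $d=2$.
\end{enumerate}
Up to a linear change of coordinate, $P$ belongs to the holomorphic family
\begin{equation}\label{family}
P_t(z)=a^DP_*(z/a)+b,\qquad t=(a,b)\in\C^*\times\C,
\end{equation}
where $P_*=(z^d+1)^d$ or $P_*=z^3-3z$, and $D=\deg P_*$. The polynomial $P_t$ is monic and centered. It has exactly two critical values $v_1,v_2$, and each critical point has local degree $d$. An affine conjugacy class contains a bounded number of parameters $t$. A quasiconformal deformation of $P_t$ is again in \eqref{family}, up to affine conjugacy, because a branched covering of $\C$ with two critical values is rigid.

We put $\delta=d^2$. Unless stated otherwise, constants depend only on $P_*$. They never depend on the period $n$ introduced below.

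\subsection{Frames and types}

\begin{definition}
Let $n=n_1+n_2$ with $n_1,n_2\geq2$. A \emph{frame} for $P=P_t$ is a sequence of Jordan disks $U_0,\dots,U_n$ such that
\begin{itemize}
\item $U_{j+1}$ is a component of $P^{-1}(U_j)$;
\item $\ov U_0,\dots,\ov U_{n-1}$ are pairwise disjoint and $\ov U_n\subset U_0$;
\item $v_1\in U_n$, $v_2\in U_{n_2}$, and $P$ has degree $d$ on $U_1$ and on $U_{n_2+1}$.
\end{itemize}
Then $g=P^n:U_n\to U_0$ is polynomial-like of degree $\delta$, with critical values $w_1=v_1$ and $w_2=P^{n_2}(v_2)$. The \emph{modulus} of the frame is $\Mod(U_0\setminus\ov U_n)$. The frame has \emph{depth} at least $T$ if $g^T(w_1)$ and $g^T(w_2)$ are defined. The \emph{marked points} are the points $P^i(v_\nu)$, $0\leq i<n_\nu$, $\nu=1,2$. There is one in each of $U_1,\dots,U_n$.
\end{definition}

If the depth is at least $T$, pulling back continues the sequence up to $U_{(T+1)n}$, with $\ov U_{j+n}\subset U_j$. For $s\leq Tn$ we set
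$$\Sigma^s=\C\setminus(\ov U_s\cup\dots\cup\ov U_{s+n-1}),$$
and we call the removed disks the \emph{holes} of $\Sigma^s$. The map $P$ is unbranched over $\Sigma^s$, and
\begin{equation}\label{incl}
\Sigma^s\subset\Sigma^{s+1},\qquad P^{-1}(\Sigma^s)\subset\Sigma^{s+1}.
\end{equation}
The first inclusion is a homotopy equivalence. We use it to identify homotopy classes on all these surfaces.

\begin{definition}
Consider two framed maps $P,\wt P$ with the same $n_1,n_2$. Let $h$ be an orientation preserving homeomorphism of $\C$ which sends $U_j$ to $\wt U_j$ for $0\leq j<n$, and marked points to marked points. Suppose that $\wt P\circ h_1=h\circ P$ for a homeomorphism $h_1$ which sends $U_j$ to $\wt U_j$ for $1\leq j\leq n$, and which is isotopic to $h$ as a map between planes with $n$ holes. Then the isotopy class of $h$ relative to the marked points is an \emph{equivalence}, and the two frames have the same \emph{type}.
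\end{definition}

In other words, collapsing the holes to points turns $P$ into a postcritically finite topological polynomial, and the type is its Thurston class. The type is unchanged when $t$ is perturbed and $U_0$ is kept fixed. It is also unchanged when the frame is replaced by a frame $U'$ with $U'_j\supset U_{sn+j}$. We only consider types which contain a frame of infinite depth.

\begin{lemma}\label{lem:unique}
Between two frames of the same type there is exactly one equivalence.
\end{lemma}
\begin{proof}
The postcritical set of the collapsed map is a single cycle containing critical points. By the theorem of Berstein and Levy \cite[Chapter 10]{H}, this map is equivalent to a polynomial. By the uniqueness in Thurston's theorem \cite{DH93}, a self-equivalence is then isotopic to an affine map. This affine map fixes $n$ points, so it is the identity.
\end{proof}

\section{The geometry of a frame}

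\subsection{The strip coordinate}

Let $\Sigma$ be the complement in $\C$ of $n$ disjoint full continua, none a point, again called holes. Let $\St=\{0<\im w<\pi\}$. For each hole $E$ we choose a universal covering $\Pi:\St\to\Sigma$ such that $\R$ corresponds to the ideal boundary of $E$. Turning once around $E$ is a translation by some $\ell>0$, the length of the closed geodesic around $E$. We call these $n$ numbers the \emph{lengths} of $\Sigma$. The \emph{funnel} $\{0<\im w\leq\pi/2\}/\ell\Z$ embeds in $\Sigma$, and the funnels of different holes are disjoint. We denote by $X$ the disjoint union of the $n$ circles $\R/\ell\Z$, with Lebesgue measure.

An \emph{arc} is a homotopy class of essential oriented paths joining two holes, possibly equal. An arc starting from $E$ ends on a boundary interval $I+i\pi$ of $\St$. In this way the arcs correspond to disjoint intervals $I\subset X$. The reversed arc gives an interval $I^*$ of the same length. Far from the ends of $I$, the change between the two strip coordinates is exponentially close to a map $w\mapsto c+i\pi-w$ with $c\in\R$. This defines an isometry $x\mapsto x^*$ from $I$ to $I^*$. The extremal width of the family of paths from $\R$ to $I+i\pi$ is $|I|/\pi+O(1)$, and it increases when the holes are enlarged.

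\begin{lemma}\label{lem:six}
There are at most $6n$ intervals whose closed $\log2$-neighborhoods cover $X$. Every interval longer than $2\log2$ is one of them.
\end{lemma}
\begin{proof}
Divide the convex core of $\Sigma$ according to the nearest boundary geodesic, working in the universal cover. Each edge of this Voronoi decomposition is crossed by an arc. These arcs are simple, disjoint and non-homotopic, so there are at most $3(n-1)$ of them, or $6(n-1)$ with orientations. The projections of the edges to the boundary geodesics cover these geodesics, except for finitely many points facing the cusp at $\infty$.

If two boundary geodesics are at distance $h$, the corresponding interval has length $2\log\coth(h/2)$. Their bisector projects to the concentric interval of length $2\log\coth(h/4)$. Since $\coth(h/4)\leq2\coth(h/2)$, the first claim follows. The second holds because the intervals are disjoint.
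\end{proof}

Suppose that $P^k$ is unbranched over $\Sigma$, that $P^{-k}(\Sigma)\subset\Sigma'$, and that a hole $E'$ of $\Sigma'$ is a component of $P^{-k}(E)$, of degree $e$. Then there is a locally univalent map $\phi:\St\to\St$ preserving $\R$ such that
$$P^k\circ\Pi'\circ\phi=\Pi,\qquad \phi(w+e\ell)=\phi(w)+\ell'.$$
It extends by reflection to a self-map of $\{|\im w|<\pi\}$. By the maximum principle and the Schwarz lemma,
\begin{equation}\label{schwarz}
\im\phi(w)\leq\im w\ \text{ on }\St,\qquad 0<\phi'\leq1\ \text{ on }\R,\qquad \ell'\leq e\ell.
\end{equation}
The inverse of $\phi|_\R$ induces a covering of circles of degree $e$, with derivative at least $1$. By Harnack's inequality, $\phi'$ varies by a bounded factor on real intervals of bounded length. Up to real translations the maps $\phi$ form a normal family, which gives two more properties for $x\in\R$.
\begin{enumerate}
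\item[(N1)] If $\phi'(x)\geq1/M$, then $\phi(\St)$ contains the upper half of $D(\phi(x),c)$, where $c=c(M)>0$. Moreover, at $w=x+i\pi/4$ we have $\im\phi(w)\geq c$, $|\phi'(w)|\geq c$ and $|\phi(w)-\phi(x)|\leq1/c$.
\item[(N2)] Given $R,c>0$, if $\phi'(x)$ is close enough to $1$, then $\phi(\St)$ contains the rectangle $\{|\re w-\phi(x)|\leq R,\ 0<\im w\leq\pi-c\}$.
\end{enumerate}

\subsection{Three lemmas}

An arc of a frame is \emph{periodic} if, for some $k\geq1$, one of its lifts under $P^k$ joins two holes and is homotopic to it. This is a property of the collapsed map, hence of the type.

\begin{lemma}\label{lem:aperiodic}
There are no periodic arcs.
\end{lemma}
\begin{proof}
We may take a frame of infinite depth, and use as holes the $n$ small filled Julia sets. A periodic arc gives a map $\phi$, with $\Sigma'=\Sigma$ and $e>1$, which preserves $\R$ and a second boundary interval. Since $\phi(x+e\ell)=\phi(x)+\ell$, it has a fixed point on $\R$. It is not an automorphism of $\{|\im w|<\pi\}$, so this point attracts all of $\St$. The same holds for a point of the second interval, which is absurd.
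\end{proof}

\begin{lemma}\label{lem:broken}
There is a constant $b_0$ with the following property. Let $J$ be a segment of length $b_0$ in one of the intervals of $\Sigma^{s+6n}$, and let $Q=J\times(0,\pi)\subset\St$. Then $\Pi(Q)$ is not contained in $P^{-6n}(\Sigma^s)$.
\end{lemma}
\begin{proof}
Suppose that it is. For $0\leq k\leq6n$, the map $P^k\circ\Pi$ sends $Q$ into $\Sigma^{s+6n-k}$, by \eqref{incl}. It lifts to a map $Q\to\St$ which is a right inverse of the corresponding $\phi$. This lift is therefore injective, and it sends the horizontal sides of $Q$ into two distinct boundary intervals. So it defines an arc $\alpha_k$ of width at least $b_0/\pi$. The width of $\alpha_k$ in $\Sigma^s$ is at least as large. If $b_0$ is large, Lemma~\ref{lem:six} shows that $\alpha_k=\alpha_{k'}$ for some $k<k'$. This arc is periodic, contrary to Lemma~\ref{lem:aperiodic}.
\end{proof}

For $x\in X$ put $z(x)=\Pi(x+i\pi/4)$ and $r(x)=|\Pi'(x+i\pi/4)|$. Assume that all the lengths are at least $2$. Then $\Pi$ is univalent on $(x-1,x+1)\times(0,\pi/2)$. By the Koebe and Beurling estimates, the distance from $z(x)$ to the holes is at least $cr(x)$, while the hole $E$ corresponding to $x$ meets $D(z(x),Cr(x))$ and has diameter at least $cr(x)$.

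Let $V$ be a finite subset of the holes, containing two points which realize the diameter of each hole. We call $x$ \emph{$L$-regular} if $V\cap D(z(x),L^2r(x))$ has diameter at most $r(x)/L$.

\begin{lemma}\label{lem:area}
The points which are not $L$-regular have measure at most $C(L)\,\#V$. If $L$ is large and $x$ is $L$-regular, then $\diam E\geq L^2r(x)/2$, and the disk $B=D(z(x),Lr(x))$ satisfies
$$\rho_{B\setminus V}(z(x))\leq\frac{C}{r(x)\log L}.$$
\end{lemma}
\begin{proof}
The function $(\rho_{\C\setminus V}\circ\Pi)^2|\Pi'|^2$ is subharmonic, and the funnels are embedded and disjoint. Hence
$$\int_X\big(\rho_{\C\setminus V}(z(x))\,r(x)\big)^2dx\leq C\operatorname{area}(\C\setminus V)\leq2\pi C\,\#V,$$
where the area is hyperbolic. At a point which is not regular, comparison with a twice punctured plane bounds the integrand below by $c(L)>0$. This proves the first claim.

At a regular point, the two points of $V$ realizing $\diam E$ cannot both lie in $D(z(x),L^2r(x))$, which gives the second claim. Finally, $B\setminus V$ contains either $D(z(x),\sqrt L\,r(x))$, or an annulus $\{r(x)/L<|z-v|<Lr(x)/2\}$ with $cr(x)\leq|z(x)-v|\leq\sqrt L\,r(x)$. This gives the third.
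\end{proof}

\subsection{The a priori bounds}

\begin{proposition}\label{prop:halving}
There exist $N$ and $\Lambda_0$ with the following property. If a frame has depth at least $6N+12$, and all the lengths of $\Sigma^0$ are at most $\Lambda$, where $\Lambda\geq\Lambda_0$, then all the lengths of $\Sigma^{6n(N+1)}$ are at most $\Lambda/2$.
\end{proposition}
\begin{proof}
Write $S_s=\Sigma^{6ns}$, $F=P^{6n}$ and $\Delta=\delta^6$. Let $X_s$ be the union of the circles of $S_s$, and let $\gamma:X_s\to X_{s-1}$ be the covering induced by $F$. It has degree $\Delta$ on each circle, and $\gamma'\geq1$.

The lengths decrease with $s$. By \eqref{schwarz}, every length of $S_{s+1}$ is at most $\delta$ times every length of $S_s$. So if the conclusion fails, all the lengths of $S_0,\dots,S_N$ lie in $[\Lambda/2\delta,\Lambda]$. We show that this is impossible when $N$, and then $\Lambda$, are large enough.

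\smallskip
\emph{Step 1: expansion.} We claim that for every $\theta>0$ there is $\eps>0$, independent of $N$, such that for large $\Lambda$ we have $\gamma'\geq1+\eps$ outside a set $Z_s\subset X_s$ of measure at most $\theta n\Lambda$.

By Lemma~\ref{lem:six}, outside a set of measure $O(n)$, a point $x$ lies in an interval $I$ and far from its ends. Since $\int\gamma'\leq\Delta n\Lambda$, outside a further set of measure $4b_0\Delta n\Lambda/M$ we have
$$\int_{x^*-2b_0}^{x^*+2b_0}\gamma'\leq M.$$
Choose $M$ so that these two sets have total measure at most $\theta n\Lambda$. For the remaining $x$, let $Q$ be the rectangle of Lemma~\ref{lem:broken} centered at $x$. Apply Harnack's inequality and (N1) at the hole opposite to $x$. They show that a layer of thickness $c(M)$ along the top of $Q$ projects into $F^{-1}(S_{s-1})$. If $\gamma'(x)$ were close enough to $1$, then by (N2) the rest of $Q$ would also project into $F^{-1}(S_{s-1})$. This would contradict Lemma~\ref{lem:broken}, and the claim follows.

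\smallskip
\emph{Step 2: long intervals wrap around.} Let $\lambda=\Lambda/100\delta$, so that $|X_N|\geq50n\lambda$. By Lemma~\ref{lem:six}, the intervals of $X_N$ of length at least $\lambda$ have total length at least $43n\lambda$.

Call one of the $n$ holes \emph{bad} if, for more than half of the values $1\leq s\leq N$, the set $Z_s$ has measure greater than $\lambda/10$ on its circle. There are at most $2000\,\delta\theta n$ bad holes. We fix $\theta$, depending only on $\delta$, so small that the family $\mathcal I$ of intervals of length at least $\lambda$, with neither end of the arc on a bad hole, has total length at least $40n\lambda$.

On the circle of a hole which is not bad, take a segment of length at least $\lambda/5$. Its images under $\gamma$ never get shorter. Until they cover the circle, they gain at least $\eps\lambda/10$ at half of the steps. We fix $N>2000\,\delta/\eps$. Then $\gamma^N$ maps every such segment onto a whole circle of $X_0$.

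\smallskip
\emph{Step 3: typical points.} Let $G=F^N$. We apply Lemma~\ref{lem:area} to $S_N$ and to $S_0$. For $S_0$ we include in $V$ the critical values of $G$, of which there are at most $12Nn$.

Choose $M$ so that $(\gamma^N)'\leq M$ outside a set of measure $n\lambda$. Let $L$ be large in terms of $M$. Call $x\in X_N$ \emph{typical} if $(\gamma^N)'(x)\leq M$, if $x$ and $x'=\gamma^N(x)$ are $L$-regular, and if $x$ is far from the ends of the intervals of $\mathcal I$. Taking preimages under $\gamma^N$ multiplies measure by at most $\Delta^N$. Hence for large $\Lambda$ the other points have measure at most $2n\lambda$.

For typical $x$ let $B_x=D(z(x'),Lr(x'))$. We claim:
\begin{equation}\label{gate}
\begin{gathered}
\text{if a path crosses $[x-1,x+1]\times(0,\pi)$ from one vertical side}\\
\text{to the other, then its projection meets $G^{-1}(B_x)$.}
\end{gathered}
\end{equation}
Brownian motion from $x+i\pi/4$ hits such a path before leaving $\St$ with probability bounded below. By Beurling's estimate, the projection of the path meets $D(z(x),L_0r(x))$, where $L_0$ is an absolute constant. Here we use that the hole of $x$ is much larger than $r(x)$. So it suffices to show that $G$ maps this disk into $B_x$.

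Let $\phi$ be the lift of $G^{-1}$ with $\phi(x')=x$, and let $\zeta=\Pi(\phi(x'+i\pi/4))$. Then $G(\zeta)=z(x')$. By (N1) and Koebe's theorem,
$$|\zeta-z(x)|\leq C(M)\,r(x),\qquad |G'(\zeta)|\leq C(M)\,r(x')/r(x).$$
The component $\Omega$ of $G^{-1}(B_x)$ containing $\zeta$ is simply connected, because $G$ is a polynomial. Since $G$ is a covering over $B_x\setminus V$, Lemma~\ref{lem:area} gives
$$\rho_\Omega(\zeta)\leq\rho_{B_x\setminus V}(z(x'))\,|G'(\zeta)|\leq\frac{C(M)}{r(x)\log L}.$$
By the Koebe quarter theorem, $\Omega$ contains $D(z(x),L_0r(x))$ when $L$ is large. This proves \eqref{gate}.

\smallskip
\emph{Step 4: the contradiction.} Since $2n\lambda<40n\lambda/3$, some $I\in\mathcal I$ has typical points $x_1$ and $x_2$ in its first and last thirds. The arc of $I$ joins holes $E,E'$ of $S_N$, possibly equal. By Lemma~\ref{lem:area}, the disks $B_{x_1}$ and $B_{x_2}$ are much smaller than $G(E)$, so their closures do not cover it. There is therefore a path $\Gamma$ from $G(E)\cup G(E')$ to $\infty$ which avoids both disks and meets $G(E)\cup G(E')$ only at its initial point.

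Consider the rectangle $(x_1+1,x_2-1)\times(0,\pi)$. By Step 2, $G\circ\Pi$ maps its horizontal sides onto $\partial G(E)$ and $\partial G(E')$. So $\Gamma$ has a lift under $G$ which starts on the projection of one of these sides. This lift tends to $\infty$ and never returns to $E\cup E'$. Seen in $\St$, it must leave the larger rectangle $(x_1-1,x_2+1)\times(0,\pi)$ through a vertical side. By \eqref{gate}, $\Gamma$ meets $B_{x_1}$ or $B_{x_2}$, a contradiction.
\end{proof}

\subsection{Improving a frame}

\begin{proposition}\label{prop:reset}
There is $m_0>0$, and for each $m>0$ an integer $T(m)$, with the following property. If $P$ has a frame $U$ of modulus at least $m$ and depth at least $T(m)$, then it has a frame $U'$ of the same type and of modulus at least $m_0$, with $U'_0\supset U_{sn}$ for some $s<T(m)$.
\end{proposition}
\begin{proof}
The lengths of $\Sigma^n$ are at most $\pi\delta/m$. Apply Proposition~\ref{prop:halving} repeatedly to the frames $(U_{sn+j})_j$. All the lengths of $\Sigma^{sn}$ are then at most $\Lambda_0$, once $s$ exceeds a bound depending on $m$. Let $\ell_s$ be the length around $U_{sn}$. It decreases with $s$. Given small constants $\ell_*$ and $\kappa$, after a bounded number of further steps we find $s$ for which one of the following two cases holds.

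In each case we choose $U'_0$, and we let $U'_j\supset U_{sn+j}$ be its pullbacks. To see that $\ov U'_0,\dots,\ov U'_{n-1}$ are disjoint, it suffices to check that $\ov U'_0\cap\ov U'_j=\emptyset$ for $0<j<n$, since an intersection can be pushed forward.

\smallskip
\emph{Case 1: $\ell_s\leq\ell_*$.} Normalize $\ov U_{sn}$ to contain $0$ and have diameter $1$. The other holes lie outside $D(0,R_1)$, where $R_1\to\infty$ as $\ell_*\to0$. Take $U'_0=D(0,R)$, with $R$ large and fixed, and $R_1\gg R$. Each $U'_j$ is separated from the other holes of $\Sigma^{sn+j}$ by an annulus of modulus at least $\log(R_1/R)/2\pi\delta$.

For $j=n$, it follows from Koebe's theorem that $U'_n$ is nearly round. The annulus $U'_n\setminus\ov U_{(s+1)n}$ has modulus $(\log R)/2\pi\delta+O(1)$, so $U'_n\subset D(0,CR^{1/\delta})$. Hence the new modulus is at least $1$. For $0<j<n$, the diameter of $U'_j$ is much smaller than its distance to $U_{(s+1)n}$. As it contains a hole lying outside $D(0,R_1)$, its closure does not meet $\ov U'_0$.

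\smallskip
\emph{Case 2: $\ell_*\leq\ell_s\leq\Lambda_0$ and $\ell_{s+1}\geq(1-\kappa)\ell_s$.} Let $U'_0$ be the disk bounded by the curve $\im w=\pi/4$ of the funnel of $U_{sn}$. By \eqref{schwarz}, $\partial U'_j$ lies at height at most $\pi/4$ in the funnel of $U_{sn+j}$ in $\Sigma^{sn+j}$. For $j=n$, the positive harmonic function $\im w-\im\phi(w)$ has period $\delta\ell_s$. Its mean on the line at height $y$ is $(1-\ell_{s+1}/\delta\ell_s)y\geq y/2$. By Harnack's inequality, $\partial U'_n$ lies at height at most $\pi/4-\eps$, where $\eps>0$ depends only on $\delta\Lambda_0$.

For $1\leq j\leq n$, the inclusion $\Sigma^{sn}\subset\Sigma^{sn+j}$ lifts to a map between the annular covers around $U_{sn}$ and $U_{(s+1)n}$. Their moduli are bounded above and below, and have ratio close to $1$. If $\kappa$ is small, this lift is close to an isomorphism on compact sets. So $\partial U'_0$ lies at height between $\pi/4-\eps/2$ and $\pi/3$ in the funnel of $U_{(s+1)n}$ in $\Sigma^{sn+j}$. For $j<n$ this gives the disjointness, because funnels are disjoint. For $j=n$ it gives a modulus at least $\eps/2\Lambda_0$.
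\end{proof}

\section{The maps of a given type}

Fix a type, and a framed map of this type. Let $\T$ be the Teichm\"uller space of the complement in $\C$ of its marked points. By Lemma~\ref{lem:unique}, every framed map of this type defines a point $\tau\in\T$.

Let $\mathcal P$ be the set of pairs $(t,\tau)$ such that the marked points of $P_t$ are distinct and $\tau\in\T$ represents their complement. It is a covering of an open set of parameters, hence a complex surface, and $\tau$ is holomorphic on it.

\subsection{A proper map}

Let $A_\nu=(P_t^{n_\nu-1})'(v_\nu)$, and set
$$u=a^{(D-d)(d+1)}A_1^{d^2}A_2^{d},\qquad \varrho=|u|^{-1/(\delta-1)}.$$
The function $u$ is a polynomial in $t$, which does not vanish when $P_t$ has a frame. The number $\varrho$ is the size of the renormalization, in the following sense.

\begin{lemma}\label{lem:scale}
For a frame of modulus at least $m$ and depth at least $T$, we have $\diam U_{sn}\geq c(m)\varrho$ for $2\leq s\leq T$. If the depth is infinite, the filled Julia set $K$ of $g$ satisfies $\diam K\leq C(m)\varrho$.
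\end{lemma}
\begin{proof}
The map $g$ is the composition of a univalent map with derivative $A_1$ at $v_1$, a critical step, a univalent map with derivative $A_2$ at $v_2$, and a second critical step. A critical step has the form $v+c\,a^{D-d}\psi^d$, where $c\neq0$ is a constant and $\psi$ is univalent with derivative $1$ at the critical point.

Let $Z$ be $\ov U_{sn}$ or $K$. Its successive images contain these base points, and have collars of modulus at least $m/\delta^2$. By Koebe's theorem, $\diam g(Z)$ is comparable to $|u|(\diam Z)^\delta$. Both claims follow, since $g(Z)\supset Z$, with equality for $Z=K$.
\end{proof}

From now on $m=m_0/2$ and $T=T(m)$. Given integers $p_\nu\geq T$ and $q_\nu\geq p_\nu+2$, define a holomorphic map $B=(B_1,B_2)$ on $\mathcal P$ by
$$B_\nu=u\cdot\big(P_t^{nq_\nu}(w_\nu)-P_t^{np_\nu}(w_\nu)\big)^{\delta-1}.$$
Let $W\subset\mathcal P$ be the open set of pairs $(t,\tau)$ which satisfy $|B_1|,|B_2|<\eta$ and come from a frame of our type, of modulus greater than $m$, in which $g^{q_1}(w_1)$ and $g^{q_2}(w_2)$ are defined.

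\begin{lemma}\label{lem:proper}
There is $\eta>0$, independent of the type and of $p_\nu,q_\nu$, such that $B$ maps $W$ properly to the bidisk of radius $\eta$.
\end{lemma}
\begin{proof}
Take a point of $W$, and let $z=g^{p_\nu}(w_\nu)$ and $z'=g^{q_\nu}(w_\nu)$. Suppose that $z'\in U_{en}\setminus U_{(e+1)n}$ with $e<T$. Then $z\in U_{(e+2)n}$, and the annulus $U_{(e+1)n}\setminus\ov U_{(e+2)n}$ has modulus at least $m/\delta^{T}$. By Lemma~\ref{lem:scale}, $|z-z'|\geq c\varrho$. We choose $\eta<c^{\delta-1}$, which excludes this case. Thus $z'\in U_{Tn}$. By Proposition~\ref{prop:reset}, we may change the frame so that
\begin{equation}\label{margin}
\Mod(U_0\setminus\ov U_n)\geq2m,\qquad g^{q_\nu}(w_\nu)\in U_n.
\end{equation}

Now take a sequence $(t_k,\tau_k)\in W$ whose image stays in a compact subset of the bidisk, with frames $U^k$ satisfying \eqref{margin}. In the rest of this proof, bounds may depend on $n$.

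The sequence $t_k$ is bounded. Indeed, when a monic centered polynomial tends to infinity, one of its critical values $v$ becomes much larger than its filled Julia set. But an annulus of modulus at least $m/\delta$ separates $v$ and one periodic point from $\infty$ and another periodic point. Next, $u$ is bounded, so $\diam U^k_{2n}$ is bounded below. Since $v_2\notin U^k_0$, so is $|v_1-v_2|$, and $a$ stays away from $0$.

After extraction, $t_k\to t$, and the pointed disks $(U^k_0,v_1)$ converge in the sense of Carath\'eodory. By \eqref{margin}, the sets $\ov U^k_n$ stay in a compact part of the limit disk. Choose a Jordan disk $U_0$ compactly contained in the limit disk and close enough to it. Its pullbacks form a frame of modulus greater than $m$, for $P_t$ and for $P_{t_k}$ with $k$ large, in which $g^{q_\nu}(w_\nu)$ is defined. For $P_{t_k}$ this frame has the given type and defines $\tau_k$. Hence $(t_k,\tau_k)$ converges in $W$.
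\end{proof}

A compact analytic subset of $W$ is finite, since $t$ is locally injective on $W$. So $B$ is a finite branched covering of the bidisk.

\subsection{The degree}

\begin{lemma}\label{lem:degree}
The degree of $B$ on $W$ is bounded in terms of $q=\max(q_1,q_2)$.
\end{lemma}
\begin{proof}
At a zero of $B$ the polynomial is postcritically finite, and the orbits of $w_1,w_2$ under $g$ have at most $q$ points each. We bound the number of zeros, and then their multiplicities.

\smallskip
\emph{The number of zeros.} The straightening theorem (\cite{DH85}, \cite[Theorem A]{IK}) conjugates the two maps between the critical disks $U_1$ and $U_{n_2+1}$, near the small Julia sets, to a pair $z^d+a'$, $z^d+b'$. This pair is postcritically finite with orbits of length bounded in terms of $q$, so it belongs to a finite list depending only on $q$. It suffices to count the zeros with a given pair.

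Let $P,\wt P$ be two of them. There is a conjugacy $\psi$ between neighborhoods of their cycles of small Julia sets. Shrinking the frames, we may assume that $\psi(U_j)=\wt U_j$. Represent the equivalence by a map $h$ equal to $\psi$ on these disks. This determines $h$, up to isotopy relative to the disks, except for a number $k_j\in\Z$ of Dehn twists around each $U_j$, $j\in\Z/n\Z$.

Let $d_j$ be the degree of $P$ on $U_j$, $1\leq j\leq n$. On $U_j$, the lift $h_1$ differs from $\psi$ by a deck transformation of $P$. Hence $h^{-1}\circ h_1$ is isotopic, relative to the disks, to a product of fractional twists $\theta_j\in d_j^{-1}\Z$ around them. Adding $k_j$ twists to $h$ changes $d_j\theta_j$ by $k_{j-1}-d_jk_j$. This linear map of $\Z^n$ has determinant $\pm(\delta-1)$. So, for fixed $P$, the vector $(d_j\theta_j)$ defines an element of a group of order $\delta-1$.

If two zeros give the same element, we may adjust the twists so that they have the same $\theta_j$. Composing, we obtain a map between them which is isotopic to its lift relative to the disks, hence relative to the postcritical set. By Thurston's theorem \cite{DH93}, it is isotopic to an affine conjugacy. These two zeros then have the same $\tau$ and affinely conjugate polynomials. This bounds the number of zeros.

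\smallskip
\emph{The multiplicities.} Let $t_0$ be a zero, and let $t$ be close to $t_0$. We call a quantity \emph{small} if it is $O(|B(t)|^\alpha)$, with $\alpha>0$ depending only on $q$. The implied constant may depend on $t_0$.

The straightening theorem conjugates $g_t$ to a monic centered polynomial $R_t$ of degree $\delta$, with dilatation bounded in terms of $m$. These conjugacies are uniformly bi-H\"older near the filled Julia set of $g_{t_0}$. Consider the semialgebraic function
$$R\mapsto\max_w\ \min_{i<j\leq q}|R^i(w)-R^j(w)|,$$
where $w$ runs over the critical values of $R$. It is small at $R_t$, and it has finitely many zeros. By the \L{}ojasiewicz inequality, the distance from $R_t$ to one of these zeros is small. Going back by the conjugacy, we find that if two of the points $g_t^i(w_\nu)$, $i\leq q+1$, coincide at $t_0$, then their distance is small.

This property passes from $U_0$ to $U_1,U_2,\dots,U_n$ by pulling back, for the points of the same critical orbits. Across a univalent step it is preserved. Across a critical step it is preserved at points which are not critical at $t_0$. If a point is critical at $t_0$, the distance from its image to the critical value is small, and hence so is its distance to the critical point, with a loss of a factor $d$ in the exponent. There are only two critical steps.

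Thus all the critical relations of $P_{t_0}$ hold for $P_t$ up to a small error. By the infinitesimal form of Thurston's rigidity (\cite{BE}, \cite{LSS}), no nonzero deformation of the monic centered polynomial $P_{t_0}$ preserves all these relations to first order. Hence $|t-t_0|$ is small. In other words, $|B(t)|\geq c|t-t_0|^k$ for an integer $k$ depending only on $q$. By Rouch\'e's theorem, $B$ has the same multiplicity at $t_0$ as its Taylor polynomial of degree $k$. By B\'ezout's theorem, this is at most $k^2$.
\end{proof}

\begin{proposition}\label{prop:bounded}
There is an integer $M$, independent of the type, with the following property. The points of $\T$ defined by frames of infinite depth are covered by at most $M$ sets of diameter at most $M$.
\end{proposition}
\begin{proof}
Let $x=(t,\tau)$ come from a frame of infinite depth. By Proposition~\ref{prop:reset} we may assume that its modulus is at least $m_0$. By Lemma~\ref{lem:scale}, the points $g^{T+2i}(w_\nu)$ lie in a disk of radius $C\varrho$. Among boundedly many of them, two are very close compared with $\varrho$. So there are $p_\nu,q_\nu$, bounded by a constant, such that $x\in W$ and $|B_\nu(x)|\leq\eta/2$.

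There are boundedly many choices of $p_\nu,q_\nu$, and by Lemma~\ref{lem:degree} the degree of $B$ is at most a constant $M_1$. It remains to show that $\tau(x)$ is at bounded distance from the value of $\tau$ at a zero of $B$.

The complex line through $0$ and $B(x)$ meets the bidisk in a disk, which we identify with the unit disk. Let $Y$ be the normalization of a component of its preimage passing through $x$. Then $B$ maps $Y$ properly onto the unit disk, with degree at most $M_1$, and $|B(x)|\leq1/2$.

For $y\in Y$ let $\beta$ be the Bers embedding of $\T$ based at $\tau(y)$. We have $\|\beta\|\leq6$, and by the Ahlfors--Weill theorem, points with $\|\beta\|\leq1$ are at distance at most $\log3$ from $\tau(y)$. The function
$$\zeta\mapsto\sum_{B(y')=\zeta}\log\frac{\|\beta(\tau(y'))\|}6,$$
with the fiber counted with multiplicity, is subharmonic and nonpositive. It is at most $\log|\zeta-B(y)|+O(1)$ near $B(y)$. So it is at most the logarithm of the pseudohyperbolic distance from $\zeta$ to $B(y)$. If this distance is at most $6^{-M_1}$, then some $y'$ over $\zeta$ satisfies $\|\beta(\tau(y'))\|\leq1$. A bounded number of such steps leads from $x$ to a zero of $B$.
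\end{proof}

\subsection{The finiteness theorem}

\begin{theorem}\label{thm:finite}
Consider a sequence of types for which $n_1,n_2\to\infty$. Let $\mathcal F$ be the set of parameters $t$ such that all cycles of $P_t$ in $\C$ are repelling and $P_t$ has a frame of infinite depth of each of these types. Then $\mathcal F$ is finite.
\end{theorem}
\begin{proof}
We first claim that among any $M+1$ elements of $\mathcal F$, two are conjugate by an $e^M$-quasiconformal map which is conformal on the basin of infinity.

By Proposition~\ref{prop:bounded}, there are two of them, $P$ and $\wt P$, such that for infinitely many of the types the equivalence is represented by an $e^M$-quasiconformal map $h_0$. These maps send $v_\nu$ to $\wt v_\nu$, so they form a compact family. Modify them outside a fixed large disk, with bounded dilatation, so that they respect the B\"ottcher coordinates near $\infty$.

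Let $Y$ be the set of the points $P^i(v_\nu)$, $0\leq i<n_\nu-1$. By the definition of an equivalence, $h_0$ has a lift $h_1$ which is isotopic to it relative to $Y$. As long as $s<\min(n_1,n_2)-1$, the set $P^{-s}(Y)$ contains the critical values, so this isotopy can be lifted repeatedly. We obtain maps $h_s$ with
$$\wt P\circ h_{s+1}=h_s\circ P,\qquad h_{s+1}=h_s\ \text{ on }P^{-s}(Y).$$
They are uniformly quasiconformal, with dilatation at most $e^M$ on the Julia set $J$. They are conformal on domains which exhaust the basin of infinity as $s\to\infty$.

Let the type and $s$ tend to infinity, and take limits $H$ and $H'$ of $h_s$ and $h_{s+1}$. They are $e^M$-quasiconformal, conformal on the basin, and $\wt P\circ H'=H\circ P$. They agree on $J$, because the sets $P^{-s}(v_1)$ converge to $J$. By the boundary uniqueness theorem they also agree on the basin. There are no other Fatou components, so $H=H'$, and the claim is proved.

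Suppose now that $\mathcal F$ is infinite. Apply the claim to $M+1$ maps, no two of which are affinely conjugate. We find $P\in\mathcal F$ with an invariant Beltrami differential $\mu\neq0$ supported on $J$, and we may assume that $|\mu|=1$ on its support. For $0<s<1$ let $\chi_s$ have Beltrami coefficient $s\mu$. Its dilatation is $K_s=(1+s)/(1-s)$. Suitably normalized, $\chi_s\circ P\circ\chi_s^{-1}$ belongs to $\mathcal F$.

There are at most $D-1$ quasiconformal maps which commute with $P$ and are conformal on the basin of infinity, since this basin is dense. Let $K_*$ bound their dilatations. Choose $s_0<\dots<s_M$ with $K_{s_{i+1}}>e^MK_*K_{s_i}$. By the claim, two of the deformations, with parameters $s<s'$, are conjugate by a map $H$ as above. Then $\chi_{s'}^{-1}\circ H\circ\chi_s$ commutes with $P$ and is conformal on the basin. Hence $K_{s'}\leq e^MK_*K_s$, a contradiction.
\end{proof}

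\section{The multicorn and real cubic families}

\subsection{Results from the literature}

Let $P$ be a monic polynomial with connected Julia set and all cycles in $\C$ repelling. Its \emph{rational lamination} records which external rays of rational angle land together.

A \emph{puzzle} is formed by finitely many cycles of rays, all their preimages, and equipotentials. Suppose that the intersection $K$ of the closed puzzle pieces containing a critical point is periodic, of period $n$. Then $K$ is the filled Julia set of a polynomial-like restriction of $P^n$ (see \cite{Mi00} and \cite[Section 2]{KS}). Two distinct sets $K_i=P^i(K)$ are separated by a pair of rays of the puzzle, and can meet only at their landing point. The polynomial is \emph{infinitely renormalizable} if $n$ can be arbitrarily large. We use the following facts.
\begin{enumerate}
\item[(F1)] A rational ray lands stably under perturbation, if the orbit of its landing point contains no critical point \cite[Appendix B]{GM}.
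\item[(F2)] If $P$ is not infinitely renormalizable, it has no invariant line field on its Julia set. Moreover, it is quasiconformally conjugate, and hence affinely conjugate, to every such polynomial with the same rational lamination \cite[Theorems 1.1 and 1.2]{KS}.
\item[(F3)] Straightening is injective. That is, among maps with a given puzzle for which all critical points fall into periodic sets $K$, a map is determined by the hybrid classes of its renormalizations, marked by external rays. See \cite[Theorem B]{IK}, and \cite[Section 5]{IM} for the multicorns.
\end{enumerate}

\subsection{The density theorem}

\begin{theorem}\label{thm:main}
Let $d\geq2$, and suppose that hyperbolic maps are dense in the family $z^d+c$. Then they are dense in the family $\ov z^d+c$. If $d=2$, they are also dense among real cubic polynomials.
\end{theorem}
\begin{proof}
For cubics with two distinct real critical points, density is contained in \cite{KSS}. So we consider the two families of Section 2. Suppose that one of them contains a disk $\mathcal U$ of non-hyperbolic maps.

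\smallskip
\emph{Step 1: the lamination is constant.} The two critical orbits of $P$ are exchanged by the symmetry, which is $f$ or $\sigma$. If one of them escapes or is attracted by a cycle, then $P$ is hyperbolic. So on $\mathcal U$ the Julia sets are connected and there are no attracting cycles.

There are no indifferent cycles either. For the multicorns, an indifferent parameter lies on the boundary of a hyperbolic component \cite{MNS}. For a real cubic, add a small multiple of a real polynomial which vanishes on the cycle and has derivative $-P'$ there. The cycle becomes attracting, and straightening symmetrically on a large disk gives a nearby real cubic with an attracting cycle.

If one critical orbit is finite, so is the other, and this happens for countably many parameters. Let $\mathcal U'$ be their complement in $\mathcal U$. It is path connected. By (F1), the rational lamination is constant on $\mathcal U'$ and all puzzles move continuously. No critical point crosses the boundary of a puzzle piece. By (F2), the maps of $\mathcal U'$ are infinitely renormalizable. The periodic sets $K$ persist over $\mathcal U'$, and depend upper semicontinuously on the parameter.

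A given periodic point belongs to no $K_i$ when $n$ is large. Indeed, it would belong to a number of them proportional to $n$, whereas it is the landing point of finitely many rays. In particular we may enlarge the puzzles and assume that they are invariant under the symmetry.

\smallskip
\emph{Step 2: holomorphic renormalizations.} Suppose that for some puzzle the cycle $(K_i)$ contains only one of the two critical values of $P$. For the multicorns this means that $K$ has even period under $f$. The renormalization is then unicritical of degree $d$.

On a smaller disk $\mathcal U_0$ centered at a point of $\mathcal U'$, the renormalizations form a continuous family of polynomial-like maps. Their Julia sets are connected on $\mathcal U_0\cap\mathcal U'$, hence on $\mathcal U_0$. Marking by a ray and straightening, we get a map $\chi$ from $\mathcal U_0$ to the connectedness locus $\mathcal M_d$ of $z^d+c$. No attracting cycle occurs, so by our hypothesis $\chi(\mathcal U_0)\subset\partial\mathcal M_d$.

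Points of $\partial\mathcal M_d$ are quasiconformally rigid, and a limit of straightenings is quasiconformally conjugate to the straightening of the limit \cite{DH85}. Hence $\chi$ is continuous. The renormalization at the second critical value is determined by symmetry, so (F3) shows that $\chi$ is injective on $\mathcal U_0\cap\mathcal U'$. Choose a circle in this set. Its image is a Jordan curve, and $\chi(\mathcal U_0)$ contains the domain bounded by this curve. This is impossible, since $\partial\mathcal M_d$ has no interior.

\smallskip
\emph{Step 3: antiholomorphic renormalizations.} We may now assume that all the cycles $(K_i)$ contain both critical values. For the multicorns, $n$ is odd, and we put $A=f^n$.

For the cubics, $\sigma(K)$ is $K$ or $K_{n/2}$. Since $P$ is monotone on $\R$, a compact subset of $\R$ invariant under $P^n$ contains a point of period at most $2$. So for large $n$ no $K_i$ meets $\R$. Hence $\sigma(K)=K_{n/2}$, and we put $A=\sigma\circ P^{n/2}$.

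In both cases $A$ is antiholomorphic and maps each $K_i$ onto itself. We claim that for large $n$ the sets $K_i$ are pairwise disjoint. Suppose that $K_0\cap K_s=\{\alpha\}$. Then $A$ fixes $\alpha$ and reverses the cyclic order of the sectors between the puzzle rays at $\alpha$, so it fixes at most two sectors. Hence no third set $K_i$ contains $\alpha$. If $2s\not\equiv0\pmod n$, the sets $K_{2s},K_{3s},\dots,K_{-s}$ form a chain which joins $K_s$ to $K_0$ and avoids $\alpha$. This is impossible, because $K_s$ and $K_0$ are separated by rays landing at $\alpha$. Thus $s=n/2$. This cannot happen for odd $n$, and for the cubics it gives $\alpha\in\R$, which has been excluded. The claim is proved.

Pulling back a polynomial-like neighborhood enough times, we obtain a frame of infinite depth around the sets $K_i$, with $|n_1-n_2|\leq1$. By upper semicontinuity, for nearby parameters in $\mathcal U'$ the perturbed frame still contains the sets $K_i$. So the type is locally constant, and hence constant on $\mathcal U'$. As $n$ can be arbitrarily large, Theorem~\ref{thm:finite} shows that $\mathcal U'$ is finite. This contradiction ends the proof.
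\end{proof}

\begin{corollary}\label{cor:main}
Hyperbolic maps are dense in the family $\ov z^2+c$, and in the space of real cubic polynomials.
\end{corollary}
\begin{proof}
The Mandelbrot set is locally connected by \cite{MLC}. By \cite{DH84}, hyperbolic maps are therefore dense in the family $z^2+c$, and Theorem~\ref{thm:main} applies with $d=2$.
\end{proof}

\end{document}
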